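# Sums of Squares of Bounded Length for Polynomial Matrices and the Pythagoras Number of Compact Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many squares are needed in a denominator-free certificate of positivity. Choi, Dai, Lam and Reznick proved in 1982 that the Pythagoras number of a real affine variety is finite for curves, and infinite for the plane and in every dimension above two. The case of general surfaces remained open. We show that it is finite for every compact surface, singular or not. Thus a compact real algebraic set has finite Pythagoras number exactly when its dimension is at most two. The result follows from a theorem on matrices: on a compact nonsingular surface, every positive semidefinite polynomial matrix is a sum of squares whose number is bounded by an absolute constant. For positive definite matrices we obtain, in any dimension, a bound depending only on the number of variables. As applications, the multivariate Fejér–Riesz theorem and the Positivstellensätze of Reznick, Putinar and Scherer–Hol hold with a number of squares independent of the degree. The proofs combine finitely atomic matrix-valued measures, quadratic form theory and univariate polynomial identities.

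## 1. Introduction

Sum-of-squares (SOS) certificates are a basic tool in polynomial optimization, robust control and multidimensional signal processing [6, 12, 21]. Their size has two measures: the degree, and the number of squares, which is the rank of a Gram matrix. This paper concerns the second.

Let $A=\mathbb R[\mathbf x]/\mathfrak a$, where $\mathbf x=(x_1,\dots,x_n)$ and $n\ge1$, and let $\mathcal X\subseteq\mathbb R^n$ be the real zero set of the ideal $\mathfrak a$. Write $\ell(f)$ for the least number of squares in $A$ that add up to $f$. The *Pythagoras number* of $A$ is

$$
P(A):=\sup\{\ell(f)\mid f \text{ is a sum of squares in } A\}.\tag{PN}
$$

We ask when it is finite, under the following hypothesis.

**Assumption 1.** The set $\mathcal X$ is compact.

Several classical questions fit this setting. For the torus, (PN) counts the factors in a multivariate Fejér–Riesz theorem. For the sphere, it controls the number of squares in Hilbert's 17th problem with powers of $\|\mathbf x\|^2$ as denominators. It also controls the ranks in Putinar-type certificates on a ball.

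Choi, Dai, Lam and Reznick [5] proved that $P(A)<\infty$ if $A$ has dimension one, that $P(\mathbb R[x_1,x_2])=\infty$, and that $P(A)=\infty$ if $\dim\mathcal X\ge3$; see also [9]. Their work left open whether $P(A)$ is infinite whenever $\dim\mathcal X=2$. Further surfaces with infinite Pythagoras number were found in [3]. To our knowledge, no surface with finite Pythagoras number was known, and the question was undecided even for the sphere.

Finite bounds are known when denominators are allowed, by Pfister [16] and Mahé [15], and for various two-dimensional local rings [8, 10, 18]. Scheiderer [20] proved that nonnegative polynomials on a compact nonsingular surface are SOS, without bounding the number of squares. Dritschel treated positive definite matrices on tori [6] and semidefinite matrices on the two-torus [7]. The number of squares in his results grows with the degree.

The known bounds with denominators do not transfer directly to $A$. The usual proofs of Schmüdgen's theorem [2, 22] remove a denominator by two inductions, one on the structure of a polynomial and one on a lower bound for it. Each step adds squares. We replace the first induction by a perturbation argument and the second by a single univariate identity.

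**Contributions.** Under Assumption 1 we prove the following.

1. Every symmetric matrix over $A$ that is positive definite on $\mathcal X$ is a sum of $2^{O(n)}$ matrix squares, whatever its size and degree (Theorem 4.1).
2. On a nonsingular surface, every positive semidefinite (PSD) matrix is a sum of fewer than $2^{42}$ matrix squares (Theorem 4.4). On the two-sphere, $447$ suffice. Even without the bound, this extends [20] to matrices and the existence statement of [7] to all such surfaces.
3. $P(A)$ is finite if and only if $\dim\mathcal X\le2$ (Theorem 4.6). No smoothness or reducedness is needed. This answers the question above in the negative.
4. Degree-independent bounds hold for trigonometric polynomials, for forms, and for sets defined by a polynomial matrix inequality (PMI) (Section 5).

Although (PN) is a scalar problem, our solution passes through matrices. In a related setting, Guo and Wang [12] treat PMIs without scalarizing them, represent functionals by finitely atomic matrix-valued measures, and isolate each atom by interpolation in a finite-dimensional quotient. We use atomic measures, with weights of either sign, in Proposition 3.1, and interpolation in a finite-dimensional quotient in Theorem 4.4. Matrices then serve two purposes. They remove curves of zeros that have no single defining equation, and they reduce singular surfaces to the disc.

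Section 2 contains background. Section 3 constructs short certificates near the identity matrix, and Section 4 proves the main theorems. Section 5 gives extensions, and Section 6 concludes.

## 2. Preliminaries

Throughout, $A$ is a finitely generated commutative $\mathbb R$-algebra, $\dim A$ is its Krull dimension, and $\mathcal X=\mathcal X(A)$ is its set of real points. The residue field of a prime ideal $\mathfrak p$ is $k(\mathfrak p)$. A field is *real* if $-1$ is not a sum of squares in it. We write $\mathbb S^m(A)$ for the symmetric $m\times m$ matrices over $A$, and $I$ for the identity matrix. For standard real algebra, see [4].

### 2.1. SOS matrices and their length

**Definition 2.1.** The *length* $\ell(F)$ of $F\in\mathbb S^m(A)$ is the least $L$ such that $F=\sum_{j=1}^LQ_j^\intercal Q_j$ with $Q_j\in A^{m\times m}$. It is $\infty$ if there is no such representation.

Equivalently, $\ell(F)\le L$ means that $F=Q^\intercal Q$ with $Q\in A^{Lm\times m}$. Ring homomorphisms do not increase length. For $F,H\in\mathbb S^m(A)$, $s\in A$, $E\in\mathbb S^r(A)$ and $C\in A^{r\times m}$, we have

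$$
\ell(F+H)\le\ell(F)+\ell(H),\qquad \ell(sF)\le\ell(s)\ell(F),\qquad \ell(C^\intercal EC)\le\lceil r/m\rceil\,\ell(E).\tag{2.1}
$$

Every symmetric matrix is a difference of two squares:

$$
H=\Big(\frac{H+I}2\Big)^2-\Big(\frac{H-I}2\Big)^2.\tag{2.2}
$$

### 2.2. Sums of squares with denominators

**Theorem 2.2** (Artin, Pfister; [4, Chapter 6], [13, Chapter XI], [16]). *Let $A$ be a domain of dimension $d$ with fraction field $K$. Every element of $A$ that is nonnegative on $\mathcal X$ is a sum of squares in $K$. Every sum of squares in $K$ is a sum of $2^d$ squares.*

The field $K$ need not be real here. We need a version that allows zero divisors.

**Lemma 2.3.** *Let $\dim A\le d$, and let $S$ be the set of elements lying in no minimal prime of $A$.*

(i) *A unit of $S^{-1}A$ that is a sum of squares in $k(\mathfrak p)$ for every minimal prime $\mathfrak p$ is a sum of $2^d$ squares in $S^{-1}A$.*

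(ii) *If $F\in\mathbb S^m(A)$ has length at most $L$ over $S^{-1}A$, then $\ell(a^2F)\le L$ for some $a\in S$. Moreover, $\dim A/(a^2)\le d-1$.*

*Proof.* Modulo its nilradical, $S^{-1}A$ is the product of the fields $k(\mathfrak p)$. By Theorem 2.2, the unit in (i) equals $\sigma(1+\nu)$, where $\sigma$ is a sum of $2^d$ squares and $\nu$ is nilpotent. The binomial series shows that $1+\nu$ is a square. For (ii), clear denominators. The dimension drops because $a$ lies in no minimal prime. ∎

The next lemma is a known matrix form of Cassels' theorem; compare [10, 24]. A proof is given in Appendix A.

**Lemma 2.4.** *Let $K$ be a real field and $Q\in K(\eta)^{N\times m}$. If $Q^\intercal Q$ has entries in $K[\eta]$, then $Q^\intercal Q=\widetilde Q^\intercal\widetilde Q$ for some $\widetilde Q\in K[\eta]^{N\times m}$.*

### 2.3. Finitely atomic matrix-valued measures

A finitely atomic symmetric matrix-valued measure is a finite sum $\Phi=\sum_{\mathbf z}W_{\mathbf z}\delta_{\mathbf z}$ with $W_{\mathbf z}\in\mathbb S^m(\mathbb R)$. As in [12], it *represents* the functional $F\mapsto\sum_{\mathbf z}\operatorname{tr}(F(\mathbf z)W_{\mathbf z})$.

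Let $\mathcal P_e\subseteq\mathbb S^m(\mathbb R[\mathbf x])$ be the space of matrices of degree at most $e$ in each variable. Let $Z\subseteq\mathbb R$ have $e+1$ elements. For $\mathbf z\in Z^n$, let $p_{\mathbf z}$ be the product of univariate Lagrange polynomials that equals $1$ at $\mathbf z$ and $0$ on the rest of $Z^n$.

**Proposition 2.5.** *Every linear functional $\mathscr L$ on $\mathcal P_e$ has a representing measure $\sum_{\mathbf z\in Z^n}W_{\mathbf z}\delta_{\mathbf z}$, and $\mathscr L(p_{\mathbf z}W_{\mathbf z})=\operatorname{tr}(W_{\mathbf z}^2)$.*

*Proof.* Define $W_{\mathbf z}$ by $\mathscr L(p_{\mathbf z}W)=\operatorname{tr}(WW_{\mathbf z})$ for $W\in\mathbb S^m(\mathbb R)$, and use $F=\sum_{\mathbf z}p_{\mathbf z}F(\mathbf z)$. ∎

### 2.4. Nonsingular surfaces

We say that $A$ *defines a nonsingular surface* if it is a regular domain of dimension two. This excludes complex singular points as well as real ones. Such a ring has the following standard properties.

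- **(S1)** Every height-one prime is invertible, and $A=\bigcap_{\operatorname{ht}\mathfrak p=1}A_{\mathfrak p}$. A finitely generated torsion-free module $M$ with $M=\bigcap_{\operatorname{ht}\mathfrak p=1}M_{\mathfrak p}$ is reflexive, hence projective [1].
- **(S2)** A projective module of rank $r$ is generated by $r+2$ elements [11].
- **(S3)** The algebra $A$ is generated by five elements, since a smooth affine $d$-fold over an infinite field has a closed embedding in affine $(2d+1)$-space [23].
- **(S4)** If $\mathcal X\ne\emptyset$, then $\mathcal X$ is a two-dimensional analytic manifold and the fraction field of $A$ is real. Nonzero elements of $A$ have nowhere dense zero sets in $\mathcal X$ [4].

## 3. Short certificates near the identity

**Definition 3.0.** Let $\kappa(A)\in\mathbb N\cup\{\infty\}$ be the least $\kappa$ with the following property. For every $m$ and every finite-dimensional subspace $\mathcal H\subseteq\mathbb S^m(A)$, we have $\ell(I+H)\le\kappa$ for all $H$ in some neighborhood of $0$ in $\mathcal H$.

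In particular, for each fixed $H$ we have $\ell(H+cI)\le\kappa(A)$ for all large real $c$. The aim of this section is to bound $\kappa(A)$.

### 3.1. The cube

For $J\subseteq\{1,\dots,n\}$, put $g_J:=\prod_{i\in J}(1-x_i^2)$.

**Proposition 3.1.** *Let $D\ge1$. Every $F\in\mathcal P_{2D}$ sufficiently close to $I$ can be written as $F=\sum_Jg_JQ_J^2$ with $Q_J\in\mathbb S^m(\mathbb R[\mathbf x])$.*

*Proof.* The Chebyshev polynomials satisfy $T_D(t)^2+(1-t^2)U_{D-1}(t)^2=1$. Hence $\sum_Jg_Jq_J^2=1$, where

$$
q_J:=\prod_{i\notin J}T_D(x_i)\prod_{i\in J}U_{D-1}(x_i).
$$

Let $\mathcal V_J$ be the space of symmetric matrices of degree at most $D$ in $x_i$ for $i\notin J$, and at most $D-1$ in $x_i$ for $i\in J$. The map

$$
\Psi:\prod_J\mathcal V_J\to\mathcal P_{2D},\qquad (Q_J)_J\mapsto\sum_Jg_JQ_J^2,
$$

sends $(q_JI)_J$ to $I$. Its derivative at that point is $(H_J)_J\mapsto2\sum_Jg_Jq_JH_J$. By the implicit function theorem, it suffices to show that this derivative is surjective.

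Let $\mathscr L$ be a functional vanishing on its image. Apply Proposition 2.5 with

$$
Z=\{\cos(j\pi/(2D))\mid 0\le j\le2D\}.
$$

The nodes with $j$ odd are the $D$ zeros of $T_D$. Those with $j$ even are the $D+1$ zeros of $(1-t^2)U_{D-1}$. So the Lagrange polynomial of an even node is $T_D$ times a polynomial of degree $D$. That of an odd node is $(1-t^2)U_{D-1}$ times a polynomial of degree $D-1$.

Fix an atom $\mathbf z\in Z^n$, and let $J$ be the set of indices $i$ for which $z_i$ is an odd node. Then $p_{\mathbf z}W_{\mathbf z}\in g_Jq_J\mathcal V_J$, so $\operatorname{tr}(W_{\mathbf z}^2)=0$. All weights vanish, and $\mathscr L=0$. ∎

For $n=m=1$ the derivative is a Sylvester map. Such maps were used to study low-rank univariate certificates in [14].

**Corollary 3.2.** *If $x_1,\dots,x_n$ generate $A$, then $\kappa(A)\le\sum_J\ell(g_J)$, with lengths taken in $A$.*

*Proof.* Lift a basis of $\mathcal H$ to some $\mathcal P_{2D}$, and apply Proposition 3.1 and (2.1). ∎

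### 3.2. Compact varieties

We first construct a certificate with a denominator. The induction on dimension follows Mahé's method [15].

**Lemma 3.3.** *Let Assumption 1 hold and $\dim A\le d$. Fix $m$ and $\kappa$, and suppose that*

$$
\text{for every }H\in\mathbb S^m(A)\text{ there is }\lambda\in A\text{ with }\ell(H+\lambda^2I)\le\kappa.\tag{3.1}
$$

*If $F\in\mathbb S^m(A)$ is positive definite on $\mathcal X$, then $sF=I+T$ for some $s\in A$ and $T\in\mathbb S^m(A)$ with*

$$
\ell(s)\le d+1,\qquad \ell(T)\le(d+1)\kappa+2^{d+1}-1.
$$

*Proof.* The hypotheses pass to quotients of $A$. We use induction on $d$, starting with the zero ring at $d=-1$.

Let $\Delta_1,\dots,\Delta_m$ be the leading principal minors of $F-\varepsilon I$, and put $\Delta_0=1$. Up to sign, each $\Delta_j$ is a monic polynomial in $\varepsilon$. So we can choose $\varepsilon>0$ such that $F-\varepsilon I\succ0$ on $\mathcal X$ and no $\Delta_j$ lies in a minimal prime.

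Over $S^{-1}A$, the matrix $F-\varepsilon I$ is congruent to $\operatorname{diag}(\Delta_j/\Delta_{j-1})$. By Theorem 2.2 and Lemma 2.3, there is $a\in S$ such that

$$
T_0:=a^2(F-\varepsilon I)\quad\text{satisfies}\quad\ell(T_0)\le2^d.
$$

Apply the induction hypothesis to $A/(a^2)$ and lift the squares to $A$. This gives

$$
s'F=I+T'+a^2H,\qquad \ell(s')\le d,\qquad\ell(T')\le d\kappa+2^d-1,
$$

for some $H\in\mathbb S^m(A)$. Choose $\lambda$ as in (3.1), and set $s:=s'+a^2\lambda^2/\varepsilon$. Then

$$
sF=I+T'+a^2(H+\lambda^2I)+\lambda^2T_0/\varepsilon,
$$

which gives both bounds. ∎

Condition (3.1) holds with $\kappa=\kappa(A)$. For $m=1$ it also holds with $\kappa=1$, by (2.2). Only the latter case is used in the next proof, which is Wörmann's argument [2] with the squares counted.

**Theorem 3.4.** *If Assumption 1 holds and $A$ is generated by $n\ge1$ elements, then $\kappa(A)\le5\cdot2^{7n}$.*

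*Proof.* Put $g:=1-\|\mathbf x\|^2$. Since $1-x_i^2=g+\sum_{j\ne i}x_j^2$, each $g_J$ is a form of degree $|J|\le n$ in $g,x_1^2,\dots,x_n^2$ with nonnegative coefficients. It has at most $\binom{2n}{n}\le4^n$ monomials. Therefore

$$
g_J\text{ is a sum of at most }4^n\text{ terms, each a square or }g\text{ times a square}.\tag{3.2}
$$

Scale the generators so that $g>0$ on $\mathcal X$. Lemma 3.3 with $m=\kappa=1$ and $d=n$ gives

$$
sg=1+t,\qquad\ell(s)\le n+1,\qquad\ell(t)\le n+2^{n+1}.
$$

Lift $t$ to a polynomial, and apply Proposition 3.1 to $1-t/c$ for large $c>0$. By (3.2), we obtain $c-t=\sigma_0+g\sigma_1$ with $\ell(\sigma_0),\ell(\sigma_1)\le8^n$. Using $(1+t)g=sg^2$, we find

$$
(1+c/2)^2-\|\mathbf x\|^2=(1+t)\sigma_0+sg^2\sigma_1+(t-c/2)^2+sg^2+t\|\mathbf x\|^2.
$$

Indeed, the first three terms add up to $c+c^2/4-t$, and the last two add up to $1+t-\|\mathbf x\|^2$. The right side has length at most

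$$
(2n+2+2^{n+1})8^n+n+2+n(n+2^{n+1})\le5\cdot16^n.
$$

Divide the generators by $1+c/2$. For the new generators we have $\ell(g)\le5\cdot16^n$. Now (3.2) and Corollary 3.2 give $\kappa(A)\le2^n\cdot4^n\cdot5\cdot16^n$. ∎

## 4. Certificates of bounded length on compact varieties

We first treat positive definite matrices, then semidefinite matrices on nonsingular surfaces, and finally the problem (PN).

### 4.1. The positive definite case

**Theorem 4.1.** *Let Assumption 1 hold and $\dim A\le d$. If $F\in\mathbb S^m(A)$ is positive definite on $\mathcal X$, then*

$$
\ell(F)\le(2d+3)\kappa(A)+2^{d+2}+2d+2.
$$

*In particular, $\ell(F)\le2^{O(n)}$ if $A$ is generated by $n$ elements.*

*Proof.* Put $\kappa=\kappa(A)$, and take $sF=I+T$ from Lemma 3.3. For $N>0$, set

$$
u:=s/N,\qquad E:=(1-u)(I+F/N).
$$

The matrix $E-I$ lies in the span of $sI$, $F$ and $sF$, and it tends to $0$ as $N\to\infty$. Fix $N$ so that $\ell(E)\le\kappa$.

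Choose $k$ with $2k+1\ge N^2$, and define

$$
p(\tau):=\sum_{j=0}^{2k}(1-\tau)^j,\qquad r(\tau):=p(\tau)-N^2(1-\tau)^{2k+1}.
$$

Since $\tau p(\tau)+(1-\tau)^{2k+1}=1$ and $NuF=I+T$, we have

$$
NF=N^2(1-u)^{2k}E+p(u)\,T+r(u)\,I.\tag{4.1}
$$

The polynomial $p$ is positive on $\mathbb R$, so it is a sum of two squares.

The polynomial $r$ is nonnegative on $[0,\infty)$. For $\tau\ge1$ this is clear. For $0\le\tau\le1$, each of the $2k+1$ terms of $p(\tau)$ is at least $(1-\tau)^{2k+1}$. Hence $r=r_0+\tau r_1$, where $r_0$ and $r_1$ are sums of two squares in $\mathbb R[\tau]$.

It follows from (4.1) that $\ell(F)\le\kappa+2\ell(T)+2+2\ell(s)$, which gives the stated bound. The last assertion follows from Theorem 3.4. ∎

### 4.2. The semidefinite case on surfaces

We adapt Scheiderer's scalar strategy [18, 20], which removes real curves of zeros and then works modulo the square of the given element.

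#### 4.2.1. Two reductions

**Lemma 4.2.** *Let $A$ define a nonsingular surface with $\mathcal X\neq\emptyset$, and let $F\in\mathbb S^m(A)$ be nonzero and PSD on $\mathcal X$. Then $F=C^\intercal EC$ for matrices $C,E$ over $A$ such that:*

(i) *$E$ is symmetric, has size at most $m+2$, and is PSD on $\mathcal X$;*

(ii) *$\det E\ne0$, and $\det E$ lies in no height-one prime with real residue field.*

*Proof.* Let $K$ be the fraction field of $A$. The matrix $F$ induces a nondegenerate symmetric form $b$ on $U:=K^m/\ker F$. Put $r:=\dim U$. By Theorem 2.2, every value $b(v,v)$ is a sum of squares in $K$.

Call a submodule $M\subseteq U$ *integral* if $b(M,M)\subseteq A$. The image $M_0$ of $A^m$ is integral. Every integral module containing $M_0$ lies in the finitely generated module $\{v\in U\mid b(v,M_0)\subseteq A\}$. So there is a maximal integral module $M\supseteq M_0$. By (S1), the module $\bigcap_{\operatorname{ht}\mathfrak p=1}M_{\mathfrak p}$ is integral. It therefore equals $M$, and $M$ is projective.

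Let $\mathfrak p$ have height one and real residue field. We claim that $b$ is nondegenerate on $M\otimes k(\mathfrak p)$. Over the discrete valuation ring $A_{\mathfrak p}$, the module $M_{\mathfrak p}$ has an orthogonal basis, which we may take inside $M$. For each basis vector $e$, the value $b(e,e)$ is a nonzero sum of squares. Its valuation is even because $k(\mathfrak p)$ is real.

If this valuation were positive, then $b(e,M)\subseteq\mathfrak p$ and $b(e,e)\in\mathfrak p^2A_{\mathfrak p}\cap A=\mathfrak p^2$, since $\mathfrak p$ is invertible. Then $M+\mathfrak p^{-1}e$ would be a strictly larger integral module. This proves the claim.

By (S2), we can write $M\oplus M'=A^{r+2}$. Let $b'$ be the restriction to $M'$ of the standard form on $A^{r+2}$. It is anisotropic, hence nondegenerate, over every real residue field, including $K$.

Let $E$ be the matrix of the orthogonal sum of $b$ and $b'$, and let $C$ be the matrix of $A^m\to M\subseteq A^{r+2}$. Then $F=C^\intercal EC$, and (ii) holds. For $v\in\mathbb R^{r+2}$, the element $v^\intercal Ev\in A$ is a sum of squares in $K$. By (S4) it is nonnegative on $\mathcal X$, which proves (i). ∎

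The next lemma treats one point at a time. Its method comes from work on two-dimensional local rings [5, 8, 10].

**Lemma 4.3.** *Let $A$ define a nonsingular surface, and let $E\in\mathbb S^m(A)$ be PSD on $\mathcal X$. For every maximal ideal $\mathfrak m$ and every $N\ge1$, the length of $E$ over $A/\mathfrak m^N$ is at most $4$.*

*Proof.* If $A/\mathfrak m\cong\mathbb C$, then $-1$ is a square in $A/\mathfrak m^N$ by Lemma 2.3(i), and (2.2) applies.

Otherwise $\mathfrak m$ is a point of $\mathcal X$. Choose $\xi,\eta\in\mathfrak m$ giving a basis of $\mathfrak m/\mathfrak m^2$. They are analytic coordinates near the point, and Taylor expansion identifies $A/\mathfrak m^N$ with $\mathbb R[[\xi,\eta]]/(\xi,\eta)^N$. Let $E_0$ be the Taylor polynomial of $E$ through degree $2N-1$, and put

$$
\widetilde E:=E_0+c(\xi^2+\eta^2)^NI.
$$

For large $c$, this matrix is PSD on all of $\mathbb R^2$. Indeed, the added term dominates the Taylor remainder on a small disc, and it dominates $E_0$ outside that disc.

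Diagonalize $\widetilde E$ over $\mathbb R(\xi,\eta)$ and apply Theorem 2.2. We get $\widetilde E=Q^\intercal Q$, where $Q$ has $4m$ rows. By Lemma 2.4, we may take the entries of $Q$ in $\mathbb R(\xi)[\eta]$.

Suppose that $Q$ had a pole of order $e\ge1$ at $\xi=0$. Then $Q_0:=(\xi^eQ)|_{\xi=0}$ would be a nonzero matrix over $\mathbb R[\eta]$ with $Q_0^\intercal Q_0=0$, which is impossible. So $Q$ has entries in $\mathbb R[[\xi,\eta]]$. Reducing modulo $(\xi,\eta)^N$ finishes the proof. ∎

#### 4.2.2. The length bound

**Theorem 4.4.** *Let $A$ define a nonsingular surface, and let Assumption 1 hold. If $F\in\mathbb S^m(A)$ is PSD on $\mathcal X$, then*

$$
\ell(F)\le24\kappa(A)+87<2^{42}.
$$

*Proof.* Put $\kappa=\kappa(A)$. The second inequality follows from (S3) and Theorem 3.4. By Theorem 4.1, matrices that are positive definite on $\mathcal X$ have length at most $7\kappa+22$. This covers the case $\mathcal X=\emptyset$.

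We may therefore assume $\mathcal X\ne\emptyset$ and $F\neq0$, and take $E$ from Lemma 4.2. Since $m+2\le3m$, it suffices by (2.1) to prove $\ell(E)\le8\kappa+29$. Put $\delta:=\det E$.

*Step 1: $E$ has length at most $7$ modulo $\delta^2$.* This is trivial if $\delta$ is a unit. Otherwise $A/(\delta^2)$ has dimension one, and none of its minimal primes has a real residue field. Apply Lemma 2.3 to the unit $-1$ of this ring. We obtain $a,b_1,b_2\in A$ such that

$$
-a^2\equiv b_1^2+b_2^2\pmod{\delta^2}\tag{4.2}
$$

and $A/(\delta^2,a^2)$ is finite-dimensional over $\mathbb R$.

This algebra is a finite product of quotients of rings $A/\mathfrak m^N$. By Lemma 4.3 and the Chinese remainder theorem,

$$
E\equiv\Sigma+a^2H\pmod{\delta^2}
$$

with $\ell(\Sigma)\le4$ and $H$ symmetric. By (2.2) and (4.2), the matrix $a^2H$ has length at most $3$ modulo $\delta^2$.

*Step 2: a certificate for $E+cE^2$.* By Step 1, $E=\Sigma'+\delta^2H'$ with $\ell(\Sigma')\le7$ and $H'$ symmetric. Put $B:=\operatorname{adj}(E)H'\operatorname{adj}(E)$, so that $\delta^2H'=EBE$. For large $c>0$, the matrix

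$$
E+cE^2=\Sigma'+E(B+cI)E
$$

has length at most $7+\kappa$. With $Y:=cE$, this says $\ell(Y+Y^2)\le7+\kappa$.

*Step 3: removing the quadratic term.* Choose an integer $N\ge1$ such that $0\preceq Y\preceq NI$ on $\mathcal X$. Define the polynomials

$$
q(\tau):=(1-\tau/N)^N,\qquad h(\tau):=\frac{1-(1+\tau)q(\tau)^2}{\tau}.
$$

We have $h(0)=1$. For $0<\tau\le N$ we have $(1+\tau)q(\tau)^2\le(1+\tau)e^{-2\tau}<1$. Thus $h>0$ on $[0,N]$, and $h(Y)$ is positive definite on $\mathcal X$. Finally,

$$
Y=q(Y)\,(Y+Y^2)\,q(Y)+Y\,h(Y)\,Y.
$$

Hence $\ell(E)=\ell(Y)\le(7+\kappa)+(7\kappa+22)=8\kappa+29$. ∎

#### 4.2.3. An example

**Example 4.5.** Let $A=\mathbb R[x_1,x_2,x_3]/(\|\mathbf x\|^2-1)$. Each $1-x_i^2$ is a sum of two squares, and hence so is each $g_J$. Since $g_\emptyset=1$, Corollary 3.2 gives $\kappa(A)\le15$. So every PSD polynomial matrix on the two-sphere has length at most $447$.

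Now let $F\in\mathbb S^m(\mathbb R[x_1,x_2])$ be PSD on the closed unit disc. Regard it as a matrix on the sphere, and write $F=Q^\intercal Q$ with $Q=Q_0+x_3Q_1$, where $Q_0,Q_1$ are matrices over $\mathbb R[x_1,x_2]$ with $447m$ rows. Taking the part even in $x_3$ gives

$$
F=\Sigma_0+(1-x_1^2-x_2^2)\Sigma_1,\qquad\ell(\Sigma_0),\ell(\Sigma_1)\le447,\tag{4.3}
$$

over $\mathbb R[x_1,x_2]$.

### 4.3. An application: the Pythagoras number

**Theorem 4.6.** *Let $A$ be a finitely generated $\mathbb R$-algebra satisfying Assumption 1. Then $P(A)<\infty$ if and only if $\dim\mathcal X\le2$.*

*Proof.* If $\dim\mathcal X\ge3$, then $P(A)=\infty$ by [5, 9]. Suppose that $\dim\mathcal X\le2$.

We first reduce to the case $\dim A\le2$. Let $h_1,\dots,h_t$ generate the ideal of elements vanishing on $\mathcal X$. By the real Nullstellensatz, there is $e\ge1$ such that each $-h_i^{2e}$ is a sum of squares. By (2.2), every element of $\mathfrak b:=(h_1^{2e},\dots,h_t^{2e})$ has length at most

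$$
L:=\sum_i\big(1+\ell(-h_i^{2e})\big).
$$

Thus $P(A)\le P(A/\mathfrak b)+L$. The algebra $A/\mathfrak b$ has the same real points as $A$, and its Krull dimension is $\dim\mathcal X$.

So assume $\dim A\le2$. By Noether normalization, there is a homomorphism $\mathbb R[y_1,y_2]\to A$ that makes $A$ a finite module. Let $\mathbf b=(b_1,\dots,b_r)^\intercal$ be module generators. After scaling $y_1$ and $y_2$, the image $g\in A$ of $1-y_1^2-y_2^2$ is positive on $\mathcal X$. By Theorem 4.1, $\ell(g)<\infty$.

Let $f=\sum_jf_j^2$ be any sum of squares in $A$. Write $f_j=\mathbf v_j^\intercal\mathbf b$ with $\mathbf v_j\in\mathbb R[y_1,y_2]^r$. Then $f=\mathbf b^\intercal F\mathbf b$, where $F:=\sum_j\mathbf v_j\mathbf v_j^\intercal$ is PSD on $\mathbb R^2$. Applying (4.3) to $F$ gives

$$
f=\mathbf b^\intercal\Sigma_0\mathbf b+g\,\mathbf b^\intercal\Sigma_1\mathbf b.
$$

By (2.1), $\ell(f)\le447\,r\,(1+\ell(g))$. This bound does not depend on $f$. ∎

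**Remark 4.7.** Compactness cannot be omitted, since $P(\mathbb R[x_1,x_2])=\infty$. In dimension at least three, Theorem 4.6 shows that strict positivity cannot be omitted from Theorem 4.1, even for elements already known to be SOS. Our bounds concern length only. In dimension at least two, the degrees of the squares cannot in general be bounded in terms of the degree of $F$ [19].

## 5. Extensions to the trigonometric, homogeneous and PMI settings

We begin with the Fejér–Riesz theorem. The following removes the dependence on the degree from the number of factors in the matrix results of [6, 7].

**Corollary 5.1.** *Let $F$ be a Hermitian $m\times m$ trigonometric polynomial matrix on the torus $\mathbb T^d$. If $F$ is positive definite, then $F=\sum_{j=1}^LQ_j^*Q_j$ on $\mathbb T^d$, with $Q_j\in\mathbb C[z_1,\dots,z_d]^{m\times m}$ and $L=O(d\,4^d)$. If $d=2$, then $F$ need only be PSD, and $L\le942$.*

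*Proof.* The algebra of real trigonometric polynomials is generated by the $2d$ functions $\cos\theta_i$ and $\sin\theta_i$. For these generators each $g_J$ is a square, so $\kappa\le4^d$ by Corollary 3.2. Write $F=F_1+iF_2$ with $F_1,F_2$ real. Then $F=W^*\widehat FW$, where

$$
\widehat F=\begin{bmatrix}F_1&-F_2\\F_2&F_1\end{bmatrix},\qquad W=\frac1{\sqrt2}\begin{bmatrix}I\\-iI\end{bmatrix}.
$$

Hence $F$ is a sum of $2\ell(\widehat F)$ Hermitian squares of $m\times m$ Laurent polynomial matrices. Multiplying each factor by a monomial removes negative exponents. Now apply Theorem 4.1 or Theorem 4.4 to $\widehat F$. For $d=2$ the count is $2(24\cdot16+87)=942$. ∎

Next we combine the uniform denominators of Reznick [17] and Scheiderer [20] with a bound of Pfister's type.

**Corollary 5.2.** *For every positive definite form $f$ in $n$ variables, there is $N$ such that $\|\mathbf x\|^{2N}f$ is a sum of $2^{O(n)}$ squares of forms. For $n=3$, the form need only be nonnegative, and $1788$ squares suffice.*

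*Proof.* By Theorem 4.1 or Example 4.5, $f=\sum_{j=1}^Lq_j^2$ on the unit sphere, with $L\le2^{O(n)}$ or $L\le447$. Since $f$ is even, $f=\sum_j(e_j^2+o_j^2)$ there, where $e_j$ and $o_j$ are the even and odd parts of $q_j$.

Multiply their homogeneous components by powers of $\|\mathbf x\|^2$ to obtain forms $E_j$ of degree $2k$ and $O_j$ of degree $2k-1$, for one large $k$. Then

$$
\|\mathbf x\|^{4k-\deg f}f=\sum_jE_j^2+\|\mathbf x\|^2\sum_jO_j^2,
$$

which is a sum of $(n+1)L$ squares. ∎

Finally, let $G\in\mathbb S^q(\mathbb R[\mathbf x])$. For a matrix $\Sigma$ of size $mq$ with $q\times q$ blocks $\Sigma_{ij}$, put $(\Sigma,G)_m:=[\operatorname{tr}(\Sigma_{ij}G)]_{i,j}$. The next result bounds the lengths in the theorem of Scherer and Hol [21]. Putinar's theorem is the case where $m=1$ and $G$ is diagonal.

**Corollary 5.3.** *Suppose that $R^2-\|\mathbf x\|^2=\sigma+\operatorname{tr}(\Sigma G)$ for some $R>0$, an SOS polynomial $\sigma$ and an SOS matrix $\Sigma$. Then there is a constant $L$, depending only on $G$, with the following property. Every $F\in\mathbb S^m(\mathbb R[\mathbf x])$ that is positive definite on $\{G\succeq0\}$ satisfies*

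$$
F=\Sigma_0+(\Sigma_1,G)_m,\qquad\ell(\Sigma_0),\ell(\Sigma_1)\le L.
$$

*Proof.* We use a penalty function as in [21]. Let $\mathcal B$ be the closed ball of radius $R$, choose $c>\max_{\mathcal B}\|G\|$, and put

$$
\varphi_k:=\operatorname{tr}\big((I-G/c)^{2k}G\big).
$$

By compactness, there is $\varepsilon>0$ such that $F\succeq\varepsilon I$ at all points of $\mathcal B$ where $G\succeq-\varepsilon I$. On $\mathcal B$, each eigenvalue of $G$ contributes at most $c/(2k)$ to $\varphi_k$. An eigenvalue below $-\varepsilon$ contributes at most $-\varepsilon(1+\varepsilon/c)^{2k}$. Therefore $F-\varphi_kI\succ0$ on $\mathcal B$ for large $k$.

Apply Theorem 4.1 on the sphere $x_0^2+\|\mathbf x\|^2=R^2$, and take the part even in $x_0$. This gives

$$
F-\varphi_kI=S_0+(R^2-\|\mathbf x\|^2)S_1,\qquad\ell(S_0),\ell(S_1)\le2^{O(n)}.
$$

Set $\Sigma_0:=S_0+\sigma S_1$ and $\Sigma_1:=S_1\otimes\Sigma+I_m\otimes(I-G/c)^{2k}$. These satisfy the required identity. Their lengths are at most $\ell(S_0)+\ell(\sigma)\ell(S_1)$ and $\ell(S_1)\ell(\Sigma)+1$, respectively. ∎

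## 6. Conclusions

We have shown that positive definite polynomial matrices on compact varieties, and PSD polynomial matrices on compact nonsingular surfaces, have SOS certificates whose length is independent of degree and matrix size. As a consequence, a compact real algebraic set has finite Pythagoras number precisely when its dimension is at most two.

Two questions remain. Our constants are not optimized, and we do not know the exact Pythagoras number of the sphere or the torus. We also do not determine which noncompact surfaces have finite Pythagoras number.

## Appendix A. Proof of Lemma 2.4

For a $K[\eta]$-submodule $M\subseteq K(\eta)^N$, put

$$
M^\#:=\{v\in K(\eta)^N\mid v^\intercal M\subseteq K[\eta]\}.
$$

If $M$ is finitely generated of rank $N$, then so is $M^\#$, and $M^{\#\#}=M$.

Let $M$ be the module generated by the columns of $Q$. By hypothesis, $M\subseteq M^\#$. Put $\Lambda_0:=K[\eta]^N$ and $\Lambda:=M+(M+\Lambda_0)^\#$. The modular law gives

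$$
\Lambda^\#=M^\#\cap(M+\Lambda_0)=M+(M^\#\cap\Lambda_0)=\Lambda.
$$

So every basis matrix $V$ of $\Lambda$ satisfies $V^\intercal V\in\mathrm{GL}_N(K[\eta])$. In particular, the rational function $\det V$ has degree $0$.

Define the degree of a vector as the largest degree of its entries. Since $K$ is real, every nonzero $v\in\Lambda$ satisfies $2\deg v=\deg(v^\intercal v)\ge0$. We can therefore choose a basis $V=[v_1,\dots,v_N]$ that minimizes $\sum_i\deg v_i$.

The leading coefficient vectors of this basis are linearly independent over $K$. Otherwise, take a vector of largest degree among those in a dependence relation. Subtracting polynomial multiples of the others would lower its degree.

It follows that $\sum_i\deg v_i=\deg\det V=0$, so every $v_i$ has degree $0$. The polynomial matrix $V^\intercal V$ is then constant. It equals $C^\intercal C$, where $C\in K^{N\times N}$ is the value of $V$ at $\eta=\infty$.

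Since $M\subseteq\Lambda$, we have $Q=VY$ with $Y\in K[\eta]^{N\times m}$. Hence $Q^\intercal Q=(CY)^\intercal(CY)$, and $\widetilde Q:=CY$ has the required properties. ∎
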